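\documentclass{article}
\usepackage[english]{babel}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{teor}{Theorem}[section]
\newtheorem{defi}{Definition}
\newtheorem{lema}[teor]{Lemma}
\newtheorem{prop}[teor]{Proposition}
\newtheorem{cor}[teor]{Corollary}
\newtheorem{rem}[teor]{Remark}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coprod}{Coprod}
\DeclareMathOperator{\Prod}{Prod}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Lo}{\mathcal{L}}
\newcommand{\Sp}{\mathrm{Sp}}

\begin{document}

\title{Set-generated localizations of spectra have a cogenerator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\bf Let $\T$ be the homotopy category of spectra, or any compactly generated triangulated category of pure global dimension at most one, and let $\Lo$ be a localizing subcategory generated by a set. We construct an $\Lo$-local object $Y$ such that every $\Lo$-local object is a direct summand of an iterated extension of four products of copies of $Y$. As a consequence, $\T/\Lo$ satisfies Brown representability for the dual, and every set-generated localizing subcategory of spectra is the class of acyclics of a single cohomology theory. These results need neither a model nor any axiom beyond ZFC.}
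\end{abstract}

\vspace*{1cm}

{\bf Introduction}

\vspace*{0.3cm}

In a well-generated triangulated category every set of objects generates a t-structure \cite{N2}. Saor\'in \cite{S} proved, without using a model, that the heart of such a t-structure is locally presentable, and so has a set of generators. One may ask the dual question: does generation by a set force \emph{cogeneration} by a set? For arbitrary t-structures the answer is negative already in the derived category of $\mathbb{Z}$ (Remark \ref{rem.tstructures}). This paper deals with the t-structures that are stable under shifts, that is, with the pairs $(\Lo,\Lo^\perp)$ given by Bousfield localizations. For them the question is whether $\Lo$ is the left orthogonal of one object. It lies behind three well-known problems.

The first comes from Neeman's book \cite{N}. It asks whether well-generated categories satisfy \emph{Brown representability for the dual}, meaning that every homological functor to abelian groups that preserves products is representable. This holds for compactly generated categories (see \cite{Ndual}, \cite{Kr1}), and Modoi proved it for several homotopy categories of complexes and derived categories (see \cite{Mo1}, \cite{Mo2}). The proofs start from a good supply of cogenerators. The basic examples of well-generated categories are the quotients of compactly generated ones by set-generated localizing subcategories, and these come with no evident cogenerators.

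The second concerns the homotopy category $\Sp$ of spectra, where one has inclusions
\begin{align*}
\{\text{Bousfield classes}\}&\subseteq\{\text{cohomological Bousfield classes}\}\\
&\subseteq\{\text{localizing subcategories}\}.
\end{align*}
A Bousfield class consists of the acyclics of a homology theory, and a cohomological Bousfield class of the acyclics of a cohomology theory. Hovey \cite{H} conjectured that the first inclusion is an equality, and Hovey and Palmieri \cite[Conjecture 9.1]{HP} that both are. See \cite{W} and \cite{BCHSZ} for the analogous questions in localized categories. Our subject is the second inclusion. The closest earlier result that we know is due to Krause and Stevenson \cite{KS}. They observe that a localizing subcategory is generated by a set exactly when it is the kernel of a coproduct-preserving cohomological functor to a cocomplete abelian category with exact $\alpha$-filtered colimits, for some regular cardinal $\alpha$. When $\alpha=\aleph_0$ they deduce that it is the left orthogonal of a family of pure-injective objects. That deduction uses injective objects in a functor category, which need not be available for larger $\alpha$.

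The third was raised by Casacuberta, Guti\'errez and Rosick\'y \cite{CGR}. They showed that, in the presence of a combinatorial model, Vop\v{e}nka's principle makes every localizing subcategory singly generated. They left open whether the same holds for colocalizing subcategories, under any large cardinal assumption.

The goal of this paper is to solve the first problem for all set-generated localizations of spectra, and to give positive answers to the other two in the form of Corollary B below. Our main result is the following, of which Theorem \ref{teor.main} is an extended version.

\vspace*{0.3cm}

{\bf THEOREM A}: Let $\T$ be a compactly generated triangulated category of pure global dimension $\leq 1$, for instance $\Sp$ or the derived category of a countable ring. Let $\Lo$ be a localizing subcategory generated by a set. There is an object $Y\cong Y[1]$ of $\Lo^\perp$ such that every object of $\Lo^\perp$ is a direct summand of an iterated extension of four products of copies of $Y$. Moreover $\Lo={}^\perp Y$, and $\T/\Lo$ satisfies Brown representability for the dual.

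\vspace*{0.3cm}

For spectra this gives:

\vspace*{0.3cm}

{\bf COROLLARY B}: Every localizing subcategory of $\Sp$ generated by a set is a cohomological Bousfield class. Under Vop\v{e}nka's principle, every localizing subcategory of $\Sp$ is a cohomological Bousfield class and every colocalizing subcategory of $\Sp$ is generated by one spectrum.

\vspace*{0.3cm}

The object $Y$ is explicit: it is the localization of a sufficiently large coproduct of compact objects. So the proof does not use injectivity or Brown--Comenetz duality. In \cite{S} a coproduct is written as the direct limit of its small subcoproducts. Here we use that, for morphisms out of the generators, it also behaves as their \emph{inverse} limit. In dimension one this suffices to split the coproduct off the cocone of a morphism between products.

The paper is organized as follows. Section \ref{sect.preliminaries} fixes the terminology and recalls a representability criterion. Section \ref{sect.limits} contains the two key results on coproducts. The main theorem is stated and proved in Section \ref{sect.theorem}, and applied in Section \ref{sect.applications}. Section \ref{sect.hypotheses} discusses the hypotheses. There we show that dimension one can be replaced by any finite dimension, at the price of a model and of strongly compact cardinals.

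\section{Preliminaries} \label{sect.preliminaries}

We work in ZFC unless another axiom is mentioned. Subcategories are full and closed under isomorphisms. For a class $\mathcal{X}$ of objects, $\Coprod(\mathcal{X})$ and $\Prod(\mathcal{X})$ consist of the coproducts and of the products of objects of $\mathcal{X}$. We write $X^{(I)}$ and $X^I$ for the coproduct and the product of $I$ copies of $X$. Given a regular cardinal $\alpha$, an object $X$ is \emph{$\alpha$-small} when each morphism from $X$ to a coproduct factors through a subcoproduct with fewer than $\alpha$ terms.

\subsection{Extensions and dimension}

Let $\D$ be a triangulated category. We denote by $\mathcal{X}\star\mathcal{Y}$ the class of the objects $D$ that fit in a triangle $X\to D\to Y\to X[1]$, with $X\in\mathcal{X}$ and $Y\in\mathcal{Y}$. This operation is associative. We let $\langle\mathcal{X}\rangle_n$ be the class of direct summands of objects of $\mathcal{X}\star\dots\star\mathcal{X}$, with $n$ factors. By adding split triangles one sees that
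\begin{equation} \label{eq.star}
\langle\mathcal{X}\rangle_m\star\langle\mathcal{X}\rangle_n\subseteq\langle\mathcal{X}\rangle_{m+n}.
\end{equation}
A class is \emph{closed under shifts} when it is closed under $[1]$ and $[-1]$, up to isomorphism. We put
$$\mathcal{X}^\perp=\{Z:\Hom(X,Z[n])=0\text{ for all }X\in\mathcal{X},\ n\in\mathbb{Z}\},$$
and define ${}^\perp\mathcal{X}$ dually.

\begin{defi}
A triangulated category $\D$ with coproducts has \emph{coproduct dimension $\leq n$} when $\D=\langle\Coprod(\G)\rangle_{n+1}$, for some set $\G$ of objects closed under shifts.
\end{defi}

This is a version with coproducts of Rouquier's dimension \cite{R}. The following standard lemma (cf.\ \cite{C}) supplies the examples.

\begin{lema} \label{lema.dimension}
Let $\T$ be a triangulated category with coproducts, and let $\G$ be a set of compact generators closed under shifts. Suppose that the $\G$-module $hX=\Hom(-,X)_{|\G}$ has projective dimension $\leq n$ for all $X\in\T$. Then $\T=\langle\Coprod(\G)\rangle_{n+1}$.
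\end{lema}
\begin{proof}
By compactness and Yoneda's lemma, every projective $\G$-module has the form $hP$ with $P\in\langle\Coprod(\G)\rangle_1$, and $\Hom(P,X)\cong\Hom(hP,hX)$ for such $P$. We argue by induction on the projective dimension $d$ of $hX$. If $d=0$, an isomorphism $hP\to hX$ lifts to a morphism $P\to X$, which is invertible since $\G$ generates. If $d>0$, take a triangle $X'\to P\to X\to X'[1]$ such that $P\in\Coprod(\G)$ and $hP\to hX$ is an epimorphism. Then $h(X'[1])$ has projective dimension $d-1$, and (\ref{eq.star}) applies.
\end{proof}

When $\G$ is a skeleton of the compact objects, the supremum of these projective dimensions is the \emph{pure global dimension} of $\T$. It is $\leq 1$ if this skeleton has countably many morphisms (see \cite[Section 5]{NBA}, and \cite{CS} for spectra). So the following categories have coproduct dimension $\leq 1$:
\begin{enumerate}
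\item the category $\Sp$ and the category of $p$-local spectra;
\item the derived category of a countable ring, or of a ring spectrum with countable homotopy groups;
\item the derived category of a hereditary ring $R$ of any cardinality, taking for $\G$ the shifts of $R$.
\end{enumerate}

\subsection{Well-generated categories and their localizations}

A triangulated subcategory is \emph{localizing} when it is closed under coproducts, and \emph{colocalizing} when it is closed under products. In both cases it is closed under direct summands. We need the following facts, for which we refer to \cite[Chapters 4, 8 and 9]{N} and \cite[Sections 5--7]{Kr2}.

\begin{prop} \label{prop.localization}
Let $\T$ be a well-generated triangulated category, and let $\Lo$ be a localizing subcategory generated by a set. The following assertions hold:
\begin{enumerate}
\item $\T$ has products, and each of its objects is $\alpha$-small for all large enough regular cardinals $\alpha$.
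\item The inclusion $\Lo\hookrightarrow\T$ has a triangulated right adjoint.
\item The inclusion $\Lo^\perp\hookrightarrow\T$ has a triangulated left adjoint $\lambda:\T\to\Lo^\perp$, whose kernel is $\Lo$. It induces an equivalence $\T/\Lo\simeq\Lo^\perp$, and this category is well-generated.
\end{enumerate}
\end{prop}

Products in $\Lo^\perp$ are those of $\T$. Coproducts in $\Lo^\perp$ are obtained by applying $\lambda$ to those of $\T$.

\subsection{A criterion for Brown representability for the dual}

The next result is known. It is a special case of Modoi's criterion in \cite{Mo1}, and its method goes back to Bondal and Van den Bergh \cite{BV} and Rouquier \cite{R}. We include the short proof.

\begin{prop} \label{prop.criterion}
Let $\D$ be a triangulated category with products. Suppose that $\D=\langle\Prod(Y)\rangle_m$, for some $m\geq 1$ and some object $Y\cong Y[1]$. Then every product-preserving homological functor $H:\D\to\mathrm{Ab}$ is representable.
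\end{prop}
\begin{proof}
We construct a tower $\cdots\to X_2\to X_1\to X_0$ with compatible elements $x_n\in H(X_n)$. Write $\theta_n:\Hom(X_n,-)\to H$ for the natural transformation given by $x_n$. Put $X_0=Y^{H(Y)}$ and let $x_0\in H(Y)^{H(Y)}$ be the tautological element. Given $(X_n,x_n)$, put $K_n=\Ker(\theta_{n,Y})$, and let $X_{n+1}$ be the cocone of the canonical morphism $X_n\to Y^{K_n}$. The image of $x_n$ in $H(Y^{K_n})=H(Y)^{K_n}$ is zero, so $x_n$ lifts to some $x_{n+1}\in H(X_{n+1})$.

Say that $Z$ has \emph{level $d$} when the following two conditions hold for $Z$ and all its shifts:
\begin{enumerate}
\item[(a)] $\theta_{n,Z}$ is surjective for $n\geq d$;
\item[(b)] for each $n\geq0$, every morphism in $\Ker(\theta_{n,Z})$ vanishes on $X_{n+d}$.
\end{enumerate}
By construction $Y$ has level $1$, and levels pass to products and direct summands. We claim that if $Z'\stackrel{u}{\to}Z\stackrel{v}{\to}Z''\stackrel{w}{\to}Z'[1]$ is a triangle in which $Z'$ has level $d'$ and $Z''$ has level $d''$, then $Z$ has level $d'+d''$.

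For (a), take $z\in H(Z)$ and write $H(v)(z)=\theta_{d''}(f'')$. Then $wf''\in\Ker(\theta_{d''})$, so the restriction of $f''$ to $X_{d'+d''}$ has the form $vf$. The element $z-\theta_{d'+d''}(f)$ comes from $H(Z')$, and hence lies in the image of $\theta_{d'+d''}$.

For (b), take $f\in\Ker(\theta_{n,Z})$. Since $vf$ vanishes on $X_{n+d''}$, the restriction of $f$ to this object has the form $uf'$. The element $\theta_{n+d''}(f')$ comes from $H(Z''[-1])$. By (a) for $Z''[-1]$, we can subtract from $f'$ a morphism that factors through $w[-1]$ so that $\theta_{n+d''}(f')=0$. This does not change $uf'$. Now $f'$, and therefore $f$, vanishes on $X_{n+d'+d''}$.

It follows that every object has level $m$. Thus $\theta_m$ is an epimorphism, and the restriction $\Hom(X_m,-)\to\Hom(X_{2m},-)$ factors as $\sigma\theta_m$, for some $\sigma:H\to\Hom(X_{2m},-)$. From $\theta_{2m}\sigma\theta_m=\theta_m$ we get $\theta_{2m}\sigma=1_H$. So $H$ is a direct summand of a representable functor. It is representable because idempotents split in $\D$, by the dual of \cite[Proposition 1.6.8]{N}.
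\end{proof}

\section{Coproducts as inverse limits} \label{sect.limits}

In this section $\D$ is a triangulated category with products and coproducts, $\alpha$ is a regular cardinal, and $\G$ is a set of $\alpha$-small objects closed under shifts. We fix a coproduct
$$P=\coprod_{j\in J}G_j,\qquad G_j\in\G.$$
For $K\subseteq J$ put $P_K=\coprod_{j\in K}G_j$. For $K\subseteq K'\subseteq J$ we have the canonical section $\iota_{KK'}:P_K\to P_{K'}$ and the canonical retraction $\pi_{K'K}:P_{K'}\to P_K$. We abbreviate $\iota_K=\iota_{KJ}$ and $\pi_K=\pi_{JK}$.

Let $\Omega$ be the set of subsets of $J$ of cardinality $\leq\alpha$. It is essential that the cardinality $\alpha$ itself is allowed. The retractions make $(P_K)_{K\in\Omega}$ an inverse system. The proof of the next result is a support argument, of the kind familiar from Chase's lemma and the theory of slender groups (see \cite{EM}).

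\begin{prop} \label{prop.inverse-limit}
For each $Q\in\Coprod(\G)$, the morphisms $\pi_K$ induce an isomorphism
$$\Hom(Q,P)\stackrel{\cong}{\longrightarrow}\varprojlim_{K\in\Omega}\Hom(Q,P_K).$$
\end{prop}
\begin{proof}
Both sides take coproducts in $Q$ to products, so we may assume that $Q\in\G$. Each $u:Q\to P$ then equals $\iota_K\pi_Ku$, for some $K$ with $|K|<\alpha$. This proves injectivity.

Let now $(u_K:Q\to P_K)_{K\in\Omega}$ be a compatible family.

\vspace*{0.2cm}

{\it Claim}: There is $S\subseteq J$ with $|S|<\alpha$ such that $u_K=0$ whenever $|K|<\alpha$ and $K\cap S=\emptyset$.

\vspace*{0.2cm}

Suppose that there is no such $S$. Since $\alpha$ is regular, we can choose by recursion pairwise disjoint subsets $K_\xi\subseteq J$ $(\xi<\alpha)$ with $|K_\xi|<\alpha$ and $u_{K_\xi}\neq0$. Their union $K$ belongs to $\Omega$. As $Q$ is $\alpha$-small, $u_K$ factors through $\iota_{K'K}$, for some $K'\subseteq K$ with $|K'|<\alpha$. There is a $\xi$ such that $K_\xi\cap K'=\emptyset$. Then $\pi_{KK_\xi}\iota_{K'K}=0$, whence $u_{K_\xi}=\pi_{KK_\xi}u_K=0$. This contradiction proves the claim.

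Put $u=\iota_Su_S$. We have to check that $\pi_Ku=u_K$ for all $K\in\Omega$, and by compatibility it is enough to do so when $S\subseteq K$. Choose $K'$ with $S\subseteq K'\subseteq K$ and $|K'|<\alpha$ such that $u_K$ factors through $\iota_{K'K}$. Then $u_K=\iota_{K'K}u_{K'}$. With respect to $P_{K'}=P_S\oplus P_{K'\setminus S}$, the components of $u_{K'}$ are $u_S$ and $u_{K'\setminus S}=0$. Therefore $u_K=\iota_{SK}u_S=\pi_Ku$.
\end{proof}

We restate this in terms of products. Put
$$\Pi_0=\prod_{K\in\Omega}P_K,\qquad \Pi_1=\prod_{K\subseteq K'\in\Omega}P_K.$$
Let $e:P\to\Pi_0$ be the morphism with components $\pi_K$. Let $\delta:\Pi_0\to\Pi_1$ be the morphism whose $(K,K')$-component is $\pi_{K'K}\circ\mathrm{pr}_{K'}-\mathrm{pr}_K$. Then $\delta e=0$, and Proposition \ref{prop.inverse-limit} says that the sequence
\begin{equation} \label{eq.exact}
0\longrightarrow\Hom(Q,P)\stackrel{e_*}{\longrightarrow}\Hom(Q,\Pi_0)\stackrel{\delta_*}{\longrightarrow}\Hom(Q,\Pi_1)
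\end{equation}
is exact for all $Q\in\Coprod(\G)$.

\begin{prop} \label{prop.splitting}
If $\D=\langle\Coprod(\G)\rangle_2$, then $P$ is a direct summand of the cocone of $\delta$.
\end{prop}
\begin{proof}
Take a triangle $\Pi_1[-1]\to F\stackrel{g}{\to}\Pi_0\stackrel{\delta}{\to}\Pi_1$. Since $\delta e=0$, there is $s:P\to F$ with $gs=e$. Monomorphisms split in a triangulated category. So it suffices to prove that $w=0$ whenever $w:C\to P$ satisfies $sw=0$.

After adding a direct summand to $C$ and extending $w$ by zero, we may assume that there is a triangle
$$Q_0\stackrel{a}{\longrightarrow}C\stackrel{b}{\longrightarrow}Q_1\stackrel{c}{\longrightarrow}Q_0[1],\qquad Q_0,Q_1\in\Coprod(\G).$$
We have $ewa=gswa=0$, so $wa=0$ by (\ref{eq.exact}). Hence $w=ub$ for some $u:Q_1\to P$. Now $sub=0$, so $su=vc$ for some $v:Q_0[1]\to F$.

The morphism $gv:Q_0[1]\to\Pi_0$ is killed by $\delta$, and $Q_0[1]\in\Coprod(\G)$. By (\ref{eq.exact}), there is $v':Q_0[1]\to P$ with $gv=ev'$. Then
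$$eu=gsu=gvc=ev'c.$$
Applying (\ref{eq.exact}) to $Q_1$, we obtain $u=v'c$. Therefore $w=v'cb=0$.
\end{proof}

\section{The theorem} \label{sect.theorem}

We can now state the main result. By Lemma \ref{lema.dimension}, it contains Theorem A.

\begin{teor} \label{teor.main}
Let $\T$ be a well-generated triangulated category such that $\T=\langle\Coprod(\G)\rangle_2$, for a set $\G$ closed under shifts. Let $\Lo$ be a localizing subcategory generated by a set, and let $\lambda:\T\to\Lo^\perp$ be the localization functor. Choose a regular cardinal $\alpha$ such that $\lambda G$ is $\alpha$-small in $\Lo^\perp$ for all $G\in\G$, and put
$$Y=\lambda\Big(\coprod_{n\in\mathbb{Z}}\ \coprod_{G\in\G}G[n]^{(\alpha)}\Big).$$
The following assertions hold:
\begin{enumerate}
\item $\Lo^\perp=\langle\Prod(Y)\rangle_4$. In particular, $\Lo^\perp$ is the smallest colocalizing subcategory of $\T$ that contains $Y$.
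\item $\Lo={}^\perp Y$.
\item $\T/\Lo$ satisfies Brown representability for the dual, and so does each of its localizing subcategories generated by a set.
\end{enumerate}
\end{teor}

\begin{rem}
Such a cardinal $\alpha$ exists by Proposition \ref{prop.localization}, and clearly $Y\cong Y[1]$. Taking $\Lo=0$, we see that Brown representability for the dual holds in every well-generated triangulated category of coproduct dimension $\leq1$.
\end{rem}

The proof rests on two lemmas. The first explains the use of coproduct dimension: unlike compact generation, it is inherited by localizations.

\begin{lema} \label{lema.inherit}
Let $\T$, $\Lo$ and $\lambda$ be as in Proposition \ref{prop.localization}. If $\T=\langle\Coprod(\G)\rangle_n$, then $\Lo^\perp=\langle\Coprod(\lambda\G)\rangle_n$, where the last coproducts are taken in $\Lo^\perp$.
\end{lema}
\begin{proof}
The functor $\lambda$ preserves triangles and direct summands. It preserves coproducts because it is a left adjoint, and $\lambda X\cong X$ for all $X\in\Lo^\perp$.
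\end{proof}

\begin{lema} \label{lema.four}
Let $\D$ be a triangulated category with products and coproducts. Suppose that $\D=\langle\Coprod(\G)\rangle_2$, for a set $\G$ of $\alpha$-small objects closed under shifts. Let $Y\cong Y[1]$ be an object of which every coproduct of at most $\alpha$ objects of $\G$ is a direct summand. Then $\D=\langle\Prod(Y)\rangle_4$.
\end{lema}
\begin{proof}
Let $P\in\Coprod(\G)$, and use the notation of Section \ref{sect.limits}. Each $P_K$ with $K\in\Omega$ is a direct summand of $Y$. Hence $\Pi_0$ and $\Pi_1[-1]$ belong to $\langle\Prod(Y)\rangle_1$, and the cocone of $\delta$ belongs to $\langle\Prod(Y)\rangle_2$. Proposition \ref{prop.splitting} gives $P\in\langle\Prod(Y)\rangle_2$. By (\ref{eq.star}),
$$\Coprod(\G)\star\Coprod(\G)\subseteq\langle\Prod(Y)\rangle_4,$$
and it only remains to take direct summands.
\end{proof}

{\bf Proof of Theorem \ref{teor.main}:}

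\vspace*{0.2cm}

(1) Put $\D=\Lo^\perp$. In this category $Y$ is the coproduct of $\alpha$ copies of each $\lambda G[n]$. By Lemma \ref{lema.inherit}, the hypotheses of Lemma \ref{lema.four} hold for $\D$, $\lambda\G$ and $Y$. Thus $\D=\langle\Prod(Y)\rangle_4$. Since $\D$ is closed in $\T$ under products, extensions and direct summands, the right hand side may be formed in either category.

\vspace*{0.2cm}

(2) We have $\Lo\subseteq{}^\perp Y$ because $Y\in\Lo^\perp$. If $X\in{}^\perp Y$, then $X^\perp$ is a colocalizing subcategory containing $Y$. By assertion 1 it contains $\lambda X$. So $\Hom(\lambda X,\lambda X)\cong\Hom(X,\lambda X)=0$. This gives $\lambda X=0$, that is, $X\in\Lo$.

\vspace*{0.2cm}

(3) For $\T/\Lo\simeq\D$, combine assertion 1 with Proposition \ref{prop.criterion}. Let now $\mathcal{S}\subseteq\D$ be a localizing subcategory generated by a set, and let $\Gamma:\D\to\mathcal{S}$ be the right adjoint of the inclusion. The category $\mathcal{S}$ has products, obtained by applying $\Gamma$ to those of $\D$. The functor $\Gamma$ is triangulated, preserves products, and satisfies $\Gamma S\cong S$ for $S\in\mathcal{S}$. Hence $\mathcal{S}=\langle\Prod(\Gamma Y)\rangle_4$, and Proposition \ref{prop.criterion} applies again. \hfill$\Box$

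\section{Applications} \label{sect.applications}

For a spectrum $Y$, the class ${}^\perp Y$ consists of the spectra $X$ with $Y^*(X)=0$. The cohomological Bousfield classes are, by definition, the classes of this form. Corollary B is contained in the next two results.

\begin{cor} \label{cor.spectra}
Let $\Lo$ be a localizing subcategory of $\Sp$ generated by a set, with localization functor $\lambda$. For all large enough regular cardinals $\alpha$, the spectrum
$$Y=\lambda\Big(\bigvee_{F}F^{(\alpha)}\Big),$$
where $F$ runs through the homotopy types of finite spectra, has the following properties:
\begin{enumerate}
\item A spectrum $X$ belongs to $\Lo$ if and only if $Y^*(X)=0$. Thus $\lambda$ is the localization with respect to the cohomology theory $Y^*$.
\item The local spectra form the colocalizing subcategory generated by $Y$.
\end{enumerate}
Moreover, every triangulated functor from $\Sp/\Lo$ to a triangulated category that preserves products has a left adjoint.
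\end{cor}
\begin{proof}
Apply Theorem \ref{teor.main}, taking for $\G$ a skeleton of the finite spectra. If $\Phi$ is a functor as in the last assertion, then each $\Hom(W,\Phi(-))$ is homological and preserves products. It is therefore representable, which means that $\Phi$ has a left adjoint.
\end{proof}

The acyclics of any homology theory $E_*$ are generated by a set \cite{Bo}. So Brown representability for the dual holds in the category of $E$-local spectra, for every spectrum $E$. We do not know an earlier proof even of this special case.

\begin{cor} \label{cor.vopenka}
Assume Vop\v{e}nka's principle. Let $\T$ be the homotopy category of a stable combinatorial model category, and suppose that $\T$ has coproduct dimension $\leq1$. Then every localizing subcategory of $\T$ has the form ${}^\perp Y$, and every colocalizing subcategory of $\T$ is generated by one object.
\end{cor}
\begin{proof}
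The category $\T$ is well-generated. The main results of \cite{CGR} say that, under Vop\v{e}nka's principle, each localizing subcategory of $\T$ is generated by one object, and each colocalizing subcategory has the form $\Lo^\perp$ for a localizing subcategory $\Lo$. Now apply assertions 2 and 1 of Theorem \ref{teor.main}.
\end{proof}

The theorem also has a consequence that can be stated within a module category. Call a class of modules \emph{wide} when it is closed under kernels, cokernels and extensions.

\begin{cor} \label{cor.hereditary}
Let $R$ be a hereditary ring, and let $\mathcal{W}$ be the smallest wide class of $R$-modules that is closed under coproducts and contains a given set $\mathcal{S}$. There is a module $N$ such that
$$\mathcal{W}=\{M:\Hom_R(M,N)=0=\Ext^1_R(M,N)\}.$$
\end{cor}
\begin{proof}
Each complex of $R$-modules is isomorphic in $\D(R)$ to the coproduct, and also to the product, of its shifted cohomology modules. Taking $H^0$ is a bijection from the localizing subcategories of $\D(R)$ to the wide classes closed under coproducts (see \cite[Section 2.3]{KS}). So $\mathcal{W}$ consists of the modules in the localizing subcategory $\Lo$ generated by $\mathcal{S}$. Take $Y$ as in Theorem \ref{teor.main} and put $N=H^0(Y)$. Since $Y\cong Y[1]$, we have $Y\cong\prod_{n\in\mathbb{Z}}N[n]$. Hence a module $M$ lies in $\Lo={}^\perp Y$ exactly when $\Hom_R(M,N)$ and $\Ext^1_R(M,N)$ vanish.
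\end{proof}

\section{On the hypotheses} \label{sect.hypotheses}

We first note that assertion 2 of Theorem \ref{teor.main} does not extend to all the t-structures considered in \cite{S}.

\begin{rem} \label{rem.tstructures}
Let $\mathcal{U}$ be the aisle in $\D(\mathbb{Z})$ generated by $\mathbb{Z}[1]$ and the countable groups $A$ with $\Hom(A,\mathbb{Z})=0$. An object $Z$ receives no nonzero morphism from $\mathcal{U}$ exactly when $H^i(Z)=0$ for $i<0$ and $H^0(Z)$ is $\aleph_1$-free. Suppose that $\mathcal{U}=\{X:\Hom(X,Z_i)=0\text{ for all }i\in I\}$, for a set $I$. Then the groups $H^0(Z_i)$ cogenerate the torsionfree class of $\aleph_1$-free groups. But no set cogenerates this class, by \cite[Theorem 5.4]{DG}.
\end{rem}

The hypothesis on the dimension was used in Proposition \ref{prop.splitting}, where only the two exactness statements in (\ref{eq.exact}) are available. We do not know whether ZFC proves an analogue of Theorem \ref{teor.main} in dimension two. With a model and large cardinals, any finite dimension will do. The proof adapts the ultraproduct argument showing that $\kappa$-free abelian groups are free when $\kappa$ is strongly compact (see \cite{EM}).

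\begin{teor} \label{teor.finite}
Assume that there are arbitrarily large strongly compact cardinals. Let $\T$ be the homotopy category of a presentable stable $\infty$-category, and suppose that $\T$ has coproduct dimension $\leq n$. For each localizing subcategory $\Lo$ generated by a set, there is an object $Y\cong Y[1]$ such that $\Lo^\perp=\langle\Prod(Y)\rangle_{n+1}$. Consequently $\Lo={}^\perp Y$, and $\T/\Lo$ satisfies Brown representability for the dual.
\end{teor}
\begin{proof}
The category $\D=\Lo^\perp$ is again the homotopy category of a presentable stable $\infty$-category $\mathcal{C}$. By Lemma \ref{lema.inherit}, we have $\D=\langle\Coprod(\G)\rangle_{n+1}$ for a set $\G\subseteq\D$ closed under shifts. Choose a regular $\alpha$ such that $\Hom(G,-)$ preserves $\alpha$-filtered colimits of $\mathcal{C}$, for all $G\in\G$. Then these objects are $\alpha$-small. Choose a strongly compact cardinal $\kappa>\alpha$ larger than the number of data
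\begin{equation} \label{eq.data}
\Big(G,\ \beta,\ (G'_\xi)_{\xi<\beta},\ v:G\to\coprod_{\xi<\beta}G'_\xi\Big),\qquad \beta<\alpha,\quad G,G'_\xi\in\G.
\end{equation}
Put $Y=\coprod_{m\in\mathbb{Z}}\coprod_{G\in\G}G[m]^{(\kappa)}$. We shall prove that each $P=\coprod_{j\in J}G_j$, with $G_j\in\G$, belongs to $\langle\Prod(Y)\rangle_1$. The equality $\D=\langle\Prod(Y)\rangle_{n+1}$ then follows from (\ref{eq.star}), and the remaining assertions follow as in the proof of Theorem \ref{teor.main}.

Let $I$ be the set of subsets of $J$ of cardinality $<\kappa$. By strong compactness, there is a $\kappa$-complete ultrafilter $U$ on $I$ that contains $\{K:j\in K\}$ for each $j\in J$. Form in $\mathcal{C}$ the $\kappa$-filtered colimit
$$Q=\varinjlim_{A\in U}\ \prod_{K\in A}P_K.$$
For $G\in\G$, the group $\Hom(G,Q)$ is the ultraproduct of the groups $\Hom(G,P_K)$.

Let $J^*$ be the ultraproduct of the sets $K$. Its elements are the classes of functions $s$, defined on a member of $U$, such that $s(K)\in K$. The constant functions embed $J$ in $J^*$. For each $s\in J^*$, the object $G_{s(K)}$ has a constant value $G_s$ on a member of $U$, by $\kappa$-completeness. The sections $G_{s(K)}\to P_K$ define a morphism $G_s\to Q$. Together these give
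$$\varphi:\coprod_{s\in J^*}G_s\longrightarrow Q.$$
We claim that $\Hom(G,\varphi)$ is bijective for all $G\in\G$.

Let $s_\xi$ $(\xi<\beta)$ be distinct elements of $J^*$, with $\beta<\alpha$. On some member of $U$, the $s_\xi(K)$ are all defined and distinct, and $G_{s_\xi(K)}=G_{s_\xi}$. The restriction of $\varphi$ to $\coprod_{\xi<\beta}G_{s_\xi}$ is therefore induced by split monomorphisms $\coprod_{\xi<\beta}G_{s_\xi}\to P_K$. Since $G$ is $\alpha$-small, this proves injectivity.

For surjectivity, take a family $(u_K:G\to P_K)_{K\in I}$. Factor each $u_K$ through a subcoproduct indexed by distinct elements $s_\xi(K)$, where $\xi<\beta_K<\alpha$. This attaches to each $K$ a datum as in (\ref{eq.data}). By $\kappa$-completeness, the datum is constant on a member of $U$. The functions $s_\xi$ then define distinct elements of $J^*$, and the class of $(u_K)$ is the image of the common morphism $v:G\to\coprod_{\xi<\beta}G_{s_\xi}$.

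Since $\G$ generates $\D$, the claim shows that $\varphi$ is an isomorphism. Consider the composition
$$P\stackrel{(\pi_K)}{\longrightarrow}\prod_{K\in I}P_K\longrightarrow Q\stackrel{\varphi^{-1}}{\longrightarrow}\coprod_{s\in J^*}G_s.$$
Restricting to each $G_j$, we see that it is the section associated to $J\subseteq J^*$. So $P$ is a direct summand of $\prod_{K\in I}P_K$. Each $P_K$ with $K\in I$ is a direct summand of $Y$, and hence $P\in\langle\Prod(Y)\rangle_1$.
\end{proof}

By Lemma \ref{lema.dimension}, this last theorem applies to the derived category of every ring of finite global dimension.

\begin{thebibliography}{99}

\bibitem{BCHSZ} T. Barthel, N. Castellana, D. Heard, B. Sanders, C. Zou, Local Bousfield classes via homological support, arXiv:2608.26876.

\bibitem{BV} A. Bondal, M. Van den Bergh, Generators and representability of functors in commutative and noncommutative geometry, Mosc. Math. J. 3 (2003), 1--36.

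\bibitem{Bo} A. K. Bousfield, The localization of spectra with respect to homology, Topology 18 (1979), 257--281.

\bibitem{CGR} C. Casacuberta, J. J. Guti\'errez, J. Rosick\'y, Are all localizing subcategories of stable homotopy categories coreflective?, Adv. Math. 252 (2014), 158--184.

\bibitem{C} J. D. Christensen, Ideals in triangulated categories: phantoms, ghosts and skeleta, Adv. Math. 136 (1998), 284--339.

\bibitem{CS} J. D. Christensen, N. P. Strickland, Phantom maps and homology theories, Topology 37 (1998), 339--364.

\bibitem{DG} M. Dugas, R. G\"obel, On radicals and products, Pacific J. Math. 118 (1985), 79--104.

\bibitem{EM} P. C. Eklof, A. H. Mekler, Almost free modules: set-theoretic methods, revised edition, North-Holland, 2002.

\bibitem{H} M. Hovey, Cohomological Bousfield classes, J. Pure Appl. Algebra 103 (1995), 45--59.

\bibitem{HP} M. Hovey, J. H. Palmieri, The structure of the Bousfield lattice, Contemp. Math. 239 (1999), 175--196.

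\bibitem{Kr1} H. Krause, A Brown representability theorem via coherent functors, Topology 41 (2002), 853--861.

\bibitem{Kr2} H. Krause, Localization theory for triangulated categories, in: Triangulated categories, London Math. Soc. Lecture Note Ser. 375 (2010), 161--235.

\bibitem{KS} H. Krause, G. Stevenson, The derived category of the projective line, arXiv:1709.01717.

\bibitem{Mo1} G. C. Modoi, The dual of Brown representability for homotopy categories of complexes, J. Algebra 392 (2013), 115--124.

\bibitem{Mo2} G. C. Modoi, The dual of Brown representability for some derived categories, Ark. Mat. 54 (2016), 485--498.

\bibitem{NBA} A. Neeman, On a theorem of Brown and Adams, Topology 36 (1997), 619--645.

\bibitem{Ndual} A. Neeman, Brown representability for the dual, Invent. Math. 133 (1998), 97--105.

\bibitem{N} A. Neeman, Triangulated categories, Ann. of Math. Stud. 148, Princeton Univ. Press, 2001.

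\bibitem{N2} A. Neeman, The t-structures generated by objects, Trans. Amer. Math. Soc. 374 (2021), 8161--8175.

\bibitem{R} R. Rouquier, Dimensions of triangulated categories, J. K-Theory 1 (2008), 193--256.

\bibitem{S} M. Saor\'in, Hearts of set-generated t-structures have a set of generators, arXiv preprint, 2024.

\bibitem{W} F. L. Wolcott, Variations of the telescope conjecture and Bousfield lattices for localized categories of spectra, arXiv:1307.3351.

\end{thebibliography}

\end{document}
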